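\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\be}{\mathbf E}
\newcommand{\bp}{\mathbf P}
\newcommand{\bb}{\mathbf B}
\newcommand{\bx}{\mathbf X}
\newcommand{\ca}{\mathcal A}
\newcommand{\cf}{\mathcal F}
\newcommand{\ch}{\mathcal H}
\newcommand{\cl}{\mathcal L}
\newcommand{\co}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ep}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\id}{\mathrm{Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
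\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth density for every Hurst parameter]{Smooth density for rough differential equations with arbitrary Hurst parameter and arbitrary smooth coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove H\"ormander's theorem for differential equations driven by a fractional Brownian motion of any Hurst parameter $H\in(0,1)$, with any smooth drift and diffusion vector fields. The solution, killed at its explosion time, has a smooth density wherever the parabolic bracket condition holds. No growth or nilpotency condition is imposed. The rough path above the noise may be any adapted lift which is smooth in the Malliavin sense, and examples show that neither requirement can be dropped. The proof replaces Norris' lemma and the moments of the Jacobian by a deterministic sublevel set estimate on free nilpotent groups.
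\end{abstract}

\subjclass[2020]{60H07, 60L20, 60G22}
\keywords{fractional Brownian motion, rough paths, Malliavin calculus, hypoellipticity}
\maketitle

\section{Introduction}

Consider a fractional Brownian motion (fBm) $B=(B^1,\dots,B^d)$ with Hurst parameter $H\in(0,1)$, and $C^\infty$ vector fields $V_0,\dots,V_d$ on $\R^m$. We study the law of the solution to
\begin{equation}\label{eq:sde}
dy_t=V_0(y_t)\,dt+\sum_{i=1}^dV_i(y_t)\,dB^i_t,\qquad t\in[0,T],\quad y_0\in\R^m,
\end{equation}
understood in the rough paths sense. The solution exists up to an explosion time $\zeta$, with $\zeta=\infty$ if there is no explosion on $[0,T]$. We write $\co$ for the open set on which the parabolic H\"ormander condition holds. That is, $z\in\co$ if $\R^m$ is spanned by the values at $z$ of $V_1,\dots,V_d$ and of the Lie brackets of length at least two of $V_0,\dots,V_d$.

\smallskip

For $H>1/2$, Baudoin and Hairer \cite{BH} obtained a smooth density for $y_t$ under H\"ormander's condition. In the rough case, existence of a density is due to Cass and Friz \cite{CF}. Hu and Tindel \cite{HT} proved smoothness for $1/3<H<1/2$, $V_0=0$ and $\co=\R^m$, when the vector fields have bounded derivatives, are nilpotent, and have constant brackets. The algebraic assumptions were then removed for vector fields of class $C_b^\infty$ (bounded together with all derivatives). This was done by Hairer and Pillai \cite{HP} for $H>1/3$, and by Cass, Hairer, Litterer and Tindel \cite{CHLT} for $H>1/4$ and other Gaussian noises. Both results rest on the integrability of the Jacobian established by Cass, Litterer and Lyons \cite{CLL}, and both need the bracket condition only at $y_0$. Finer properties of the density are studied in \cite{BFO,GOT,GW}, always for $H>1/4$.

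\smallskip

Two restrictions remain in this theory. The first is a global bound on the coefficients. H\"ormander's original theorem \cite{Ho} is local and needs none, but for $H\ne1/2$ there is no Kolmogorov equation to which it could be applied. The second is the threshold $H>1/4$. For $H\le1/4$ and $d\ge2$ the piecewise linear approximations of the L\'evy area diverge \cite{CQ}, and no square integrable lift can depend locally on the increments of $B$ \cite{ChF}. Adapted lifts do exist, as shown by Nualart and Tindel \cite{NT} and, in a stationary form, by Xu \cite{Xu}. Equation \eqref{eq:sde} thus makes sense, but the Malliavin derivative of its solution is no longer given by the usual variation of constants formula. We know of no H\"ormander theorem in this range.

\smallskip

We remove both restrictions. Call a geometric rough path above $B$ \emph{admissible} if it is adapted and if its natural H\"older bounds hold in all Malliavin--Sobolev norms (Hypothesis \ref{hyp:lift}). The canonical lift is admissible for $H>1/4$, and the lift of \cite{NT} is admissible for all $H<1/2$.

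\begin{theorem}\label{thm:main}
Let $H\in(0,1)$, let $V_0,\dots,V_d$ be any $C^\infty$ vector fields on $\R^m$, and let \eqref{eq:sde} be driven by any admissible lift of $B$. Then for all $y_0\in\R^m$ and $t\in(0,T]$, the restriction to $\co$ of the measure $\bp(t<\zeta,\ y_t\in dz)$ has a $C^\infty$ density $p_t$. Moreover, for each compact $K\subset\co$ there is $\kappa>0$ such that, for all multi-indices $\alpha$,
\begin{equation}\label{eq:bound}
\sup_{z\in K}|\partial^\alpha p_t(z)|\le c_{K,\alpha}\,t^{-\kappa(m+|\alpha|)},
\end{equation}
with $c_{K,\alpha}$ independent of $y_0$ and $t$.
\end{theorem}

If $\co=\R^m$ and there is no explosion, the law of $y_t$ therefore has a smooth density. Here are two such cases. The second contains \cite[Theorem 1.1]{HT}, since vector fields with bounded derivatives are complete.

\begin{corollary}\label{cor:global}
Let $H\in(0,1)$ and $\co=\R^m$. Suppose that $V_0,\dots,V_d$ are either of class $C_b^\infty$, or complete and generating a nilpotent Lie algebra. Then, for every admissible lift, $\zeta=\infty$ and $y_t$ has a $C^\infty$ density on $\R^m$ for all $t\in(0,T]$.
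\end{corollary}

The assumptions are tested in Section \ref{sec:examples}. Already on the Heisenberg group, the law of $y_t$ can be singular if the lift is not adapted, or if it is adapted but not Malliavin smooth. Notice also that we impose the bracket condition at the arrival point, as in \cite{Ho}. Hence Theorem \ref{thm:main} does not contain the result of \cite{CHLT} when $y_0\in\co\neq\R^m$. We show that this is unavoidable: a condition at $y_0$ alone does not give a smooth density for polynomially growing coefficients, nor for $C_b^\infty$ coefficients and a general admissible lift.

\smallskip

The proof has two ingredients.

\smallskip\noindent
\emph{(i)} To estimate the Fourier transform of the law at frequency $\xi$, we freeze the noise up to time $t-\ep$, where $\ep$ is a negative power of $|\xi|$. On $[t-\ep,t]$ we replace the solution by a Taylor expansion of high order. This reduces the problem to the truncated signature, that is, to the free nilpotent case. Freezing on a short final interval is a known device for It\^o processes; see \cite{FP,DM,BC1}, and \cite{BC2} for Wiener functionals with brackets of length two. Passing from the signature to the solution by a Taylor expansion goes back to Kusuoka and Stroock \cite{KS} and is used for fBm in \cite{GOT}.

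\smallskip\noindent
\emph{(ii)} We perturb the noise at finitely many scales accumulating at $t$. The logarithmic derivatives of the signature in these directions satisfy the Maurer--Cartan equation, they are explicit modulo commutators, and by adaptedness they obey scaling bounds. We prove that these three properties alone force them to span the relevant Lie algebra, outside a set of very small measure. This is the main new step. It borrows the idea of an algebra of multipliers from Kohn's proof of H\"ormander's theorem \cite{Ko}, and it uses the classical differencing argument of Weyl and van der Corput.

\smallskip

Section \ref{sec:prelim} collects what we need on rough paths and fBm. Section \ref{sec:sublevel} is deterministic and contains the estimate announced in (ii). The main results and the examples are treated in Section \ref{sec:malliavin}.

\smallskip\noindent
\textbf{Notation:} The letters $c,C$ denote positive constants whose values may vary. We write $\|\cdot\|_{k,p}$ for the norm of the Malliavin--Sobolev space $\D^{k,p}$ (see \cite{Nu}) and $\D^\infty=\bigcap_{k,p}\D^{k,p}$. A quantity is $O(\ep^\infty)$ if it is $O(\ep^q)$ for every $q$.

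\section{Rough paths above fractional Brownian motion}\label{sec:prelim}

\subsection{Words and Lie algebras}\label{sec:words}
We use words $w$ in the letters $0,1,\dots,d$, where $0$ stands for time. The length of $w$ is $|w|$. Its \emph{weight} $\|w\|$ is obtained by counting $1$ for each letter $0$ and $H$ for each other letter.

Fix $N\ge1$. Let $\mathbb T$ be the tensor algebra on $e_0,\dots,e_d$ truncated at length $N$, with orthonormal basis $(e_w)_{|w|\le N}$. Let $\fg\subset\mathbb T$ be the Lie algebra generated by $e_0,\dots,e_d$, and set $G=\exp\fg$. Our main object is the ideal
\[
\fn=\operatorname{span}(e_1,\dots,e_d)\oplus[\fg,\fg].
\]
It is graded by weight, $\fn=\bigoplus_\nu\fn_\nu$, with finitely many weights $\nu\in[H,N]$ and projections $\pi_\nu$. For $r>0$, the dilation $\Delta_r=\sum_\nu r^\nu\pi_\nu$ is an automorphism of $\fn$. Set
\[
U_{ik}=(\ad e_0)^ke_i\in\fn_{H+k},\qquad 1\le i\le d,\quad 0\le k<N.
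\]
The subalgebra generated by these elements contains $e_1,\dots,e_d$ and is stable under $\ad e_0$, so it equals $\fn$. Consequently
\begin{equation}\label{eq:generators}
\fn=\operatorname{span}(U_{ik})\oplus[\fn,\fn],
\end{equation}
and $[\fn,\fn]$ consists of the elements of $\fn$ involving only words with at least two nonzero letters.

\subsection{Cameron--Martin shifts}
We realize $B$ as a two-sided fBm on its canonical space, and let $\cf_t$ be the completion of $\sigma(B_u;\,u\le t)$. Functionals of a one-sided fBm are a special case. Let $\ch$ be the Cameron--Martin space of paths, and $I(h)$ the Gaussian variable attached to $h\in\ch$. By the spectral representation of fBm, every $h\in C_c^\infty(\R;\R^d)$ with $h(0)=0$ belongs to $\ch$, and
\begin{equation}\label{eq:cm-norm}
\|h\|_\ch^2=c_H\int_\R|\hat h(\xi)|^2|\xi|^{2H+1}\,d\xi .
\end{equation}
In particular, for $\varphi\in C_c^\infty((-1,\infty);\R^d)$ and $0<r\le t$, the norm of $u\mapsto r^H\varphi((u-t)/r)$ does not depend on $r$ or $t$. The Cameron--Martin formula reads
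\begin{equation}\label{eq:cm}
\be[F]=\be\big[F(\omega+h)\,e^{-I(h)-\|h\|_\ch^2/2}\big].
\end{equation}

\begin{lemma}\label{lem:shift}
Let $h_1,\dots,h_n\in\ch$ have norm at most $c_0$, and write $x\cdot h=\sum_ax_ah_a$ for $x\in[0,1]^n$. For $F\in\D^\infty$, the field $\tilde F(x)=F(\omega+x\cdot h)$ has a version which is smooth in $x$, and for $M\ge0$, $p\ge2$,
\[
\be\big[\|\tilde F\|_{C^M}^p\big]^{1/p}\le c(n,M,p,c_0)\,\|F\|_{M+n,2p}.
\]
\end{lemma}

\begin{proof}
For cylindrical $F$, a derivative $\partial^\alpha\tilde F(x)$ is an iterated directional Malliavin derivative of $F$, evaluated at $\omega+x\cdot h$. By the Cameron--Martin theorem and the Cauchy--Schwarz inequality, its $L^p$ norm is at most $c\|F\|_{|\alpha|,2p}$. Integrate in $x$, apply the embedding $W^{M+n,p}\subset C^M$, and conclude by density.
\end{proof}

Since the shifts preserve null sets, almost sure algebraic identities between elements of $\D^\infty$ hold for their smooth versions, simultaneously for all $x$. For the same reason, if $h$ vanishes on $(-\infty,s]$, then $F(\omega+h)=F(\omega)$ almost surely for every $\cf_s$-measurable $F$, smooth or not.

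\subsection{Admissible lifts}
A \emph{lift} of $B$ is a continuous random family $\bb^w_{st}$, indexed by $0\le s\le t\le T$ and by the words in $1,\dots,d$ of length at most $\lfloor1/H\rfloor$, which satisfies $\bb^i_{st}=B^i_t-B^i_s$, Chen's relation and the shuffle relations.

\begin{hypothesis}\label{hyp:lift}
The lift is admissible, that is:
\begin{enumerate}
\item[(a)] $\bb^w_{st}$ is $\cf_t$-measurable;
\item[(b)] $\|\bb^w_{st}\|_{k,p}\le c_{k,p,\gamma}|t-s|^{\gamma|w|}$ for all $k\ge0$, $p\ge2$ and $\gamma<H$.
\end{enumerate}
\end{hypothesis}

Condition (b) is automatic if the $\bb^w_{st}$ lie in a fixed finite sum of Wiener chaoses and $\bb$ is almost surely $\gamma$-H\"older for all $\gamma<H$. Indeed, the family $|t-s|^{-\gamma|w|}\bb^w_{st}$ is then tight. It is bounded in $L^2$ by hypercontractivity and the Paley--Zygmund inequality, and all the norms $\|\cdot\|_{k,p}$ are equivalent on a finite sum of chaoses. This applies to the canonical lift for $H>1/4$ \cite{CQ}. It also applies to the lift of \cite[Theorem 1.1]{NT}, which exists for every $H<1/2$, is adapted, is $\gamma$-H\"older for all $\gamma<H$, and consists of multiple Stratonovich integrals of deterministic kernels. Admissible lifts thus exist for every $H\in(0,1)$.

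We fix once and for all $\gamma<H$ with $\lfloor1/\gamma\rfloor=\lfloor1/H\rfloor$. By Kolmogorov's criterion, $\bb$ is a weakly geometric $\gamma$-H\"older rough path whose norm has all moments. Young pairing with time and Lyons' extension theorem \cite[Chapter 9]{FV} give the signature of $(t,B_t)$,
\[
\bx_{st}=\sum_{|w|\le N}\bx^w_{st}\,e_w\in G,\qquad \bx_{st}=\bx_{su}\bx_{ut}.
\]
Its homogeneous $\gamma$-H\"older norm $\|\bx\|_\gamma$ also has all moments.

\begin{lemma}\label{lem:extension}
For every nonempty word $w$, the variable $\bx^w_{st}$ is $\cf_t$-measurable, and $\|\bx^w_{st}\|_{k,p}\le c\,|t-s|^{\|w\|-\beta}$ for all $k,p$ and $\beta>0$.
\end{lemma}

\begin{proof}
The claim is clear for $w=0$ and for the words covered by Hypothesis \ref{hyp:lift}. Any other word has $\|w\|>1$, and pathwise $\bx^w_{uv}=O(|v-u|^\mu)$ for some $\mu>1$. Let $D_l$ be the partition of $[s,t]$ into $2^l$ equal intervals, and let $z$ denote the midpoint of $[u,v]$. Chen's relation gives
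\[
\bx^w_{st}=\sum_{l\ge0}\ \sum_{[u,v]\in D_l}\ \sum_{w=w'w''}\bx^{w'}_{uz}\,\bx^{w''}_{zv},
\]
with $w',w''$ nonempty. By induction on $|w|$ and H\"older's inequality, the $l$-th term is $\cf_t$-measurable and has $\D^{k,p}$ norm at most $c\,2^l(2^{-l}|t-s|)^{\|w\|-\beta}$. This is summable for small $\beta$.
\end{proof}

\subsection{Rough differential equations}
For $w=i_1\cdots i_k$, let $V_w$ be the differential operator $V_{i_1}\cdots V_{i_k}$, and let $\id$ be the identity map of $\R^m$. We use the following facts from \cite[Chapter 10]{FV}, in particular Theorem 10.14 and Corollary 10.15 there. If the $V_i$ are in $C_b^\infty$, equation \eqref{eq:sde} has a unique global solution. If moreover $N\ge\lfloor1/H\rfloor$ and $\delta:=\|\bx\|_\gamma|t-s|^\gamma\le1$, then
\begin{equation}\label{eq:taylor}
|y_t-y_s|\le c\,\delta,\qquad
\Big|y_t-\sum_{|w|\le N}V_w\id(y_s)\,\bx^w_{st}\Big|\le c\,\delta^N,
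\end{equation}
where $c$ depends only on $N$, $\gamma$ and the vector fields. For general smooth $V_i$, cutting off the coefficients defines a unique maximal solution on $[0,\zeta)$. By Hypothesis \ref{hyp:lift}(a), the event $\{s<\zeta\}$ and the variable $y_s\mathbf 1_{\{s<\zeta\}}$ are $\cf_s$-measurable.

\section{A sublevel set estimate}\label{sec:sublevel}

In this section $d$, $N$ and $H$ are fixed and there is no randomness. For $n\ge1$ set
\[
\ca_n=\{1,\dots,n\}\times\{1,\dots,d\}\times\{0,\dots,N-1\}.
\]
Given $R\ge1$ and $a=(j,i,k)\in\ca_n$, we write $\rho_a=R^{-j}$, $U_a=U_{ik}$ and $\nu_a=H+k$. To each index $a$ corresponds a real variable $x_a$, with partial derivative $\partial_a$.

\begin{definition}\label{def:frame}
An $(n,R)$-frame is a family $(Y_a)_{a\in\ca_n}$ of smooth maps from $[0,1]^{\ca_n}$ to $\fn$ such that, for all $a,a'\in\ca_n$:
\begin{enumerate}
\item[(F1)] $\partial_{a'}Y_a-\partial_aY_{a'}=[Y_a,Y_{a'}]$;
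\item[(F2)] $Y_a-\rho_a^{\nu_a}U_a$ takes values in $[\fn,\fn]$;
\item[(F3)] $|\partial^\alpha\pi_\nu Y_a|\le R\,\rho_a^\nu$ for all weights $\nu$ and all $|\alpha|\le n$.
\end{enumerate}
\end{definition}

We first show that no linear form can annihilate a frame to high order.

\begin{lemma}\label{lem:type}
There is an integer $A\ge1$ such that for all $R\ge A$, all $(A,R)$-frames, all points $x$ and all unit $\lambda\in\fn^*$,
\[
\max_{a\in\ca_A,\ |\alpha|\le A}|\lambda(\partial^\alpha Y_a(x))|\ge R^{-A}.
\]
\end{lemma}

\begin{proof}
Suppose not. Then for each $n$ there are $R_n\ge n$, an $(n,R_n)$-frame, a point, and a unit form $\lambda_n$ such that $|\lambda_n(\partial^\alpha Y_a)|<R_n^{-n}$ at that point for all $a\in\ca_n$ and $|\alpha|\le n$. We evaluate all functions at that point and omit $n$ from the notation. Any fixed $a$ and $\alpha$ make sense for $n$ large.

Call a real sequence \emph{negligible} if it is $O(R^{-q})$ as $n\to\infty$, for every $q$. Let $\cl$ be the vector space of bounded sequences $\mu$ in $\fn^*$ such that $\mu(\partial^\alpha Y_a)$ is negligible for each $a$ and $\alpha$. Thus $\lambda\in\cl$. Define
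\[
\fb=\{U\in\fn;\ \text{for all }\mu\in\cl,\ \mu(U)\text{ is negligible and }\mu\circ\ad U\in\cl\}.
\]
This is a Lie subalgebra, because $\mu([U,U'])=(\mu\circ\ad U)(U')$ and $\ad[U,U']=[\ad U,\ad U']$. It suffices to prove $\fb=\fn$, since this forces $\lambda_n\to0$.

We show $\fn_\nu\subset\fb$ by induction on $\nu$. Assume this for all smaller weights. As $\fb$ is a subalgebra, it then contains all elements of $[\fn,\fn]$ of weight at most $\nu$. By \eqref{eq:generators} it remains to treat $U=U_{ik}$ with $H+k=\nu$. Fix $j\ge1$ and let $a'=(j,i,k)$. By (F2) and (F3),
\begin{equation}\label{eq:split}
Y_{a'}=R^{-j\nu}U+Y'+Y'',
\end{equation}
where $Y'$ collects the remaining components of weight at most $\nu$ and $Y''$ those of larger weight. The map $Y'$ is $\fb$-valued and its derivatives are $O(R)$. The derivatives of $Y''$ are $O(R^{1-j\nu-j\beta})$, where $\beta>0$ is a lower bound for the gaps between distinct weights.

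Let $\mu\in\cl$. Expanding $Y'$ in a fixed basis of $\fb$, we see that $\mu(Y')$ is negligible. So is $\mu(Y_{a'})$, and \eqref{eq:split} yields $\mu(U)=O(R^{1-j\beta})$. Since $j$ is arbitrary, $\mu(U)$ is negligible.

Next fix $a$ and $\alpha$. By (F1), $\mu(\partial^\alpha[Y_{a'},Y_a])$ is negligible. By Leibniz' rule and the definition of $\fb$, so is $\mu(\partial^\alpha[Y',Y_a])$. Finally $\partial^\alpha[Y'',Y_a]=O(R^{2-j\nu-j\beta})$. Hence \eqref{eq:split} yields
\[
\mu([U,\partial^\alpha Y_a])=O(R^{2-j\beta}).
\]
Again $j$ is arbitrary, so $\mu\circ\ad U\in\cl$. Thus $U\in\fb$.
\end{proof}

Lemma \ref{lem:type} alone would bound the sublevel sets of a frame by a small power of the level. Smoothness of densities requires arbitrarily large powers, which we obtain by using the lemma at many separated scales.

\begin{proposition}\label{prop:sublevel}
For every integer $q\ge1$ there are $n$ and $C\geq 1$ such that, for all $R\ge C$, all $(n,R)$-frames and all $\eta\in(0,1]$,
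\[
\Leb\Big\{x\in[0,1]^{\ca_n};\ \min_{|\lambda|=1}\max_{a\in\ca_n}|\lambda(Y_a(x))|\le\eta\Big\}\le R^C\eta^q .
\]
\end{proposition}

\begin{proof}
Let $A$ be given by Lemma \ref{lem:type}. Set $k=A2^A(q+\dim\fn)$ and $J=A^2k$. Choose an integer $L$ with
\begin{equation}\label{eq:L}
LH\ge(A+2)(AJ+1)+2,
\end{equation}
and let $n=LJ+A$. All constants below depend only on $d,N,H,q$, and $R$ is assumed to be large.

Cut $[0,1]^{\ca_n}$ into at most $R^C$ cubes of side at most $\sigma:=R^{-A-2}$. Fix one of them, say $Q$, and a unit form $\lambda$. In Steps 1 to 3 we show that
\begin{equation}\label{eq:fixed}
E:=\{x\in Q;\ \max_a|\lambda(Y_a(x))|\le\eta\}\quad\text{satisfies}\quad\Leb(E)\le R^C\eta^{q+\dim\fn}.
\end{equation}

\smallskip\noindent
\textit{Step 1: A triangular system.}
For $1\le b\le J$, let \emph{block $b$} be the set of indices of $\ca_n$ whose first coordinate $j$ satisfies $Lb<j\le Lb+A$. The blocks are disjoint. Set $Y^b_a=\Delta_{R^{Lb}}Y_a$. The maps $Y_a^b$ with $a$ in block $b$, viewed as functions of the variables of that block, form an $(A,R)$-frame. Write
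\[
\lambda\circ\Delta_{R^{-Lb}}=m_b\lambda_b,\qquad|\lambda_b|=1,\qquad m_b\ge R^{-LJN}.
\]
Apply Lemma \ref{lem:type} to $\lambda_b$ at the center $x_0$ of $Q$. We obtain an index $a_b$ in block $b$ and a multi-index $\alpha_b$ in the variables of block $b$, with $|\alpha_b|\le A$, such that
\[
f_b:=\lambda_b(Y^b_{a_b})=m_b^{-1}\lambda(Y_{a_b})
\]
satisfies $|\partial^{\alpha_b}f_b(x_0)|\ge R^{-A}$. By (F3),
\begin{equation}\label{eq:upper}
|\partial^\alpha f_b|\le cR\qquad\text{for all }|\alpha|\le A+1 .
\end{equation}
In view of the size of $Q$, it follows that
\begin{equation}\label{eq:lower}
\partial^{\alpha_b}f_b\text{ has constant sign on }Q,\qquad|\partial^{\alpha_b}f_b|\ge\tfrac12R^{-A}\text{ on }Q.
\end{equation}

Now let $a'$ belong to a block $b'>b$. All weights are at least $H$, so (F3) bounds the derivatives of $Y^b_{a'}$ of order at most $n$ by $cR^{1-LH}$. By (F1) we have $\partial_{a'}Y^b_{a_b}=\partial_{a_b}Y^b_{a'}+[Y^b_{a_b},Y^b_{a'}]$. Therefore
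\begin{equation}\label{eq:triangular}
|\partial^\alpha f_b|\le cR^{2-LH}\quad\text{if $|\alpha|\le A$ and $\alpha$ involves a block }b'>b .
\end{equation}

On $E$ we have $|f_b|\le R^{LJN}\eta$. If some $\alpha_b$ is zero, then by \eqref{eq:lower} either $E$ is empty or $\eta\ge R^{-C}$, and \eqref{eq:fixed} is trivial. Otherwise the pigeonhole principle gives $r\in\{1,\dots,A\}$ and a set $S$ of $Ak$ blocks such that $|\alpha_b|=r$ for all $b\in S$.

\smallskip\noindent
\textit{Step 2: Parallelepipeds with vertices in $E$ have a short side.}
For $b\in S$, write $\partial^{\alpha_b}=\partial_{u_{b1}}\cdots\partial_{u_{br}}$, where the $u_{bl}$ are coordinate vectors of block $b$. Identify $p\in\R^k$ with a real polynomial of degree less than $k$, and define linear maps $v_1,\dots,v_r$ of bounded norm by
\[
v_l(p)=\sum_{b\in S}\sigma^{J-b}\,p(b)\,u_{bl}.
\]
Let $p_1,\dots,p_r\in\R^k$ be nonzero and $\Pi=|p_1|\cdots|p_r|$. We claim that for $b\in S$,
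\begin{equation}\label{eq:diagonal}
\partial_{v_1(p_1)}\cdots\partial_{v_r(p_r)}f_b=\sigma^{r(J-b)}\Big(p_1(b)\cdots p_r(b)\,\partial^{\alpha_b}f_b+O(R^{-A-1}\Pi)\Big).
\end{equation}
Indeed, expand the left side as a sum over $(b_1,\dots,b_r)\in S^r$. The term with all $b_l=b$ is the main term. If all $b_l\le b$ and some $b_l<b$, we gain a factor $\sigma$, and \eqref{eq:upper} bounds the term by $c\,\sigma^{r(J-b)}\sigma R\,\Pi$. If some $b_l>b$, then \eqref{eq:triangular} and \eqref{eq:L} bound the term by $cR^{2-LH}\Pi\le c\,\sigma^{AJ+1}\Pi$. This proves \eqref{eq:diagonal}.

The polynomial $p_1\cdots p_r$ is nonzero and has degree less than $Ak=|S|$, so it does not vanish identically on $S$. By homogeneity and compactness, there is $b\in S$ with $|p_1(b)\cdots p_r(b)|\ge c\,\Pi$. For this $b$, \eqref{eq:lower} shows that the derivative \eqref{eq:diagonal} has constant sign and modulus at least $R^{-C}\Pi$ on $Q$.

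Suppose that the $2^r$ points $x+\sum_l\theta_lv_l(p_l)$, $\theta\in\{0,1\}^r$, all lie in $E$. As $Q$ is convex, we may integrate \eqref{eq:diagonal} over $\theta\in[0,1]^r$. The result is an alternating sum of the values of $f_b$ at these points. Hence $R^{-C}\Pi\le2^rR^{LJN}\eta$, and so
\begin{equation}\label{eq:short}
\min_l|p_l|\le(R^C\eta)^{1/r}.
\end{equation}

\smallskip\noindent
\textit{Step 3: Counting parallelepipeds.}
Let $p,p'$ be independent and uniform on $[0,1]^k$, and let $E'\subset Q$ be measurable. The function $x\mapsto\be[\mathbf 1_{E'}(x+v_l(p))]$ has integral $\Leb(E')$ and is supported in a set of bounded volume. The Cauchy--Schwarz inequality gives
\[
\Leb(E')^2\le c\,\be\big[\Leb\big(E'\cap(E'-v_l(p-p'))\big)\big].
\]
Apply this for $l=1,\dots,r$ in turn, together with Jensen's inequality. With $p_1,\dots,p_r$ independent copies of $p-p'$, we get
\[
\Leb(E)^{2^r}\le c\,\be\Big[\Leb\Big\{x;\ x+\sum_l\theta_lv_l(p_l)\in E\text{ for all }\theta\in\{0,1\}^r\Big\}\Big].
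\]
The set on the right has measure at most $1$, and it is empty unless \eqref{eq:short} holds. Each $p_l$ has a bounded density on $\R^k$. Hence $\Leb(E)^{2^r}\le c\,(R^C\eta)^{k/r}$. Since $k/(r2^r)\ge q+\dim\fn$, this proves \eqref{eq:fixed}.

\smallskip\noindent
\textit{Step 4: Conclusion.}
We have $|Y_a|\le cR$. Take an $\eta/(cR)$-net of the unit sphere of $\fn^*$, with at most $(CR/\eta)^{\dim\fn}$ elements. If $\max_a|\lambda(Y_a(x))|\le\eta$ for some unit $\lambda$, then the same holds with $2\eta$ for some element of the net. We may assume $2\eta\le1$. Summing \eqref{eq:fixed} over the net and over the cubes $Q$ finishes the proof.
\end{proof}

\section{Densities of solutions to fractional equations}\label{sec:malliavin}

We now check that the signature of an admissible lift produces frames. We then deduce the main results and discuss their assumptions.

\subsection{Derivatives of the signature}

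\begin{proposition}\label{prop:signature}
Fix $N,q\ge1$. There are $n$ and $\ep_0>0$ with the following property. Let $0<t\le T$, $0<\ep\le\min(t,\ep_0)$ and $s=t-\ep$. Then there are directions $(h_a)_{a\in\ca_n}$ in $\ch$, of uniformly bounded norm and vanishing on $(-\infty,s]$, such that the smooth random maps
\[
g(x)=\bx_{st}(\omega+x\cdot h),\qquad Y_a(x)=g(x)^{-1}\partial_ag(x)\in\fn,\qquad x\in[0,1]^{\ca_n},
\]
satisfy
\begin{equation}\label{eq:nondeg}
\Leb\big\{x;\ \max_a|\lambda(Y_a(x))|\le\ep\,|\lambda\circ\Delta_\ep|\text{ for some }\lambda\in\fn^*\setminus\{0\}\big\}\le\ep^q
\end{equation}
outside an event of probability $O(\ep^\infty)$, uniformly in $t$.
\end{proposition}

\begin{proof}
Let $n,C$ be given by Proposition \ref{prop:sublevel} for the exponent $q+1$, and set $R=\ep^{-1/C}$. By linear independence of the monomials, there are $\varphi_0,\dots,\varphi_{N-1}\in C_c^\infty((-1,\infty))$ such that
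\begin{equation}\label{eq:moments}
\int_{-1}^0\frac{u^l}{l!}\,\varphi_k'(u)\,du=\mathbf 1_{\{k=l\}},\qquad0\le k,l<N.
\end{equation}
For $a=(j,i,k)$, put $r_a=\ep\rho_a$. Let $h_a$ have $i$-th component $r_a^H\varphi_k((u-t)/r_a)$ and all other components zero. By \eqref{eq:cm-norm} these paths have bounded norm, and $h_a$ vanishes up to time $t-r_a\ge s$.

The map $g$ is $G$-valued and its $e_0$ coordinate is constant, so $Y_a$ is $\fn$-valued. We claim that $(\Delta_{1/\ep}Y_a)_a$ is an $(n,R)$-frame outside an event of probability $O(\ep^\infty)$. Proposition \ref{prop:sublevel} with $\eta=\ep$ then gives \eqref{eq:nondeg}, because $R^C\ep^{q+1}=\ep^q$.

Property (F1) follows from $\partial_{a'}Y_a=-Y_{a'}Y_a+g^{-1}\partial_{a'}\partial_ag$, and it is preserved by dilations.

For (F2), we compute modulo words with at least two nonzero letters. The remaining coordinates of $\bx$ are Young integrals:
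\[
\bx_{st}\equiv e^{(t-s)e_0}+\sum_{i=1}^d\int_s^te^{(u-s)e_0}\,e_i\,e^{(t-u)e_0}\,dB^i_u .
\]
Hence, by \eqref{eq:moments},
\[
Y_a\equiv\int_s^te^{(u-t)e_0}\,e_i\,e^{(t-u)e_0}\,dh^i_a(u)=\sum_{l<N}U_{il}\int_s^t\frac{(u-t)^l}{l!}\,dh_a^i(u)=r_a^{\nu_a}U_a .
\]
By the description of $[\fn,\fn]$ in Section \ref{sec:words}, this is (F2) for $\Delta_{1/\ep}Y_a$.

For (F3), write $g=g'g''$, where $g'$ and $g''$ are the shifted versions of $\bx_{s,t-r_a}$ and $\bx_{t-r_a,t}$. Since the lift is adapted, $g'$ does not depend on $x_a$. Thus
\[
Y_a=(g'')^{-1}\partial_ag'' .
\]
Each coordinate of $\pi_\nu Y_a$ is therefore a sum of products of coordinates of $g''$ and $\partial_ag''$, of total weight $\nu$. Lemmas \ref{lem:shift} and \ref{lem:extension} give, for all $p\ge2$ and $\beta>0$,
\[
\be\big[\|\pi_\nu\Delta_{1/\ep}Y_a\|_{C^n}^p\big]^{1/p}\le c\,\ep^{-\nu}r_a^{\nu-\beta}=c\,\rho_a^\nu\,r_a^{-\beta}.
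\]
We have $r_a\ge R^{-C-n}$, so $r_a^{-\beta}\le R^{1/2}$ for $\beta=1/(2C+2n)$. By Markov's inequality, (F3) fails with probability at most $c_pR^{-p/2}$ for every $p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\phi\in C_c^\infty(\co)$, and let $K_r$ denote the closed $r$-neighborhood of its support $K_0$. Fix $r>0$ with $K_{3r}\subset\co$. If $U\in\fn$ is an iterated bracket of the $e_i$, write $V_U$ for the same bracket of the $V_i$. By compactness there are $\ell\ge1$ and $c>0$ such that
\begin{equation}\label{eq:hormander}
\max_U|\theta\cdot V_U(z)|\ge c\qquad\text{for all }z\in K_{2r}\text{ and all unit }\theta\in\R^m,
\end{equation}
where $U$ runs over $e_1,\dots,e_d$ and the brackets of length $2$ to $\ell$. Set $\kappa=2\ell+5$. For $\xi\in\R^m\setminus\{0\}$, write $\xi=\ep^{-\kappa}\theta$ with $|\theta|=1$. We shall prove that for every integer $q\ge1$,
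\begin{equation}\label{eq:fourier}
\Phi(\xi):=\be\big[\mathbf 1_{\{t<\zeta\}}\,\phi(y_t)\,e^{\mathrm i\xi\cdot y_t}\big]=O(\ep^q)
\end{equation}
when $\ep\le t$ and $\ep$ is small, uniformly in $t$ and $y_0$. Fix $q$, choose $N\ge\max(\ell,1/H)$ with $N\gamma/2\ge q+\kappa$, and let $s=t-\ep$.

\smallskip\noindent
\textit{Step 1: Localization and Taylor expansion.}
Choose compactly supported smooth vector fields which agree with the $V_i$ near $K_{3r}$. The event $\Omega_1=\{\|\bx\|_\gamma\le\ep^{-\gamma/2}\}$ has probability $1-O(\ep^\infty)$. On $\Omega_1$ and for small $\ep$, \eqref{eq:taylor} shows that all solutions of the modified equation move by less than $r$ during $[s,t]$.

Consequently, on $\Omega_1$, if $u\in[s,t]$, $u<\zeta$ and $y_u\in K_{2r}$, then $t<\zeta$, the path $y$ solves the modified equation on $[u,t]$, and $|y_t-y_u|<r$. It follows that $t<\zeta$ and $y_t\in K_0$ imply $y_s\in K_{2r}$. Indeed, otherwise $y_u$ would be at distance exactly $2r$ from $K_0$ for some $u\in(s,t)$, and $y_t$ could not belong to $K_0$. Define
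\[
Z=\mathbf 1_{\{s<\zeta,\ y_s\in K_{2r}\}},\qquad P=\sum_{|w|\le N}V_w\id(y_s)\,\bx^w_{st},
\]
with $P=0$ if $Z=0$. On $\Omega_1\cap\{Z=1\}$ we have $t<\zeta$, and $|y_t-P|\le c\,\ep^{N\gamma/2}$ by \eqref{eq:taylor}. By the choice of $N$,
\begin{equation}\label{eq:step1}
\Phi(\xi)=\be\big[Z\,\phi(P)\,e^{\mathrm i\xi\cdot P}\big]+O(\ep^q).
\end{equation}

\smallskip\noindent
\textit{Step 2: Reduction to a finite dimensional integral.}
Take $n$, $h_a$, $g$ and $Y_a$ from Proposition \ref{prop:signature}. Fix a smooth function $\psi$ of integral one, compactly supported in $(0,1)^{\ca_n}$, and set
\[
W(x)=\psi(x)\exp\big(-I(x\cdot h)-\tfrac12\|x\cdot h\|_\ch^2\big).
\]
The $h_a$ have bounded norm, so $\|W\|_{C^q}$ is bounded in $L^2$. The variables $Z$ and $Zy_s$ are $\cf_s$-measurable, hence unaffected by the shifts $x\cdot h$. Averaging \eqref{eq:cm} against $\psi$, we obtain
\begin{equation}\label{eq:step2}
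\be\big[Z\,\phi(P)\,e^{\mathrm i\xi\cdot P}\big]=\be\Big[Z\int\phi(P(x))\,e^{\mathrm i|\xi|F(x)}\,W(x)\,dx\Big],
\end{equation}
where $P(x)=\sum_{|w|\le N}V_w\id(y_s)\,g^w(x)$ and $F(x)=\theta\cdot P(x)$.

Let $\Omega_2$ be the event on which \eqref{eq:nondeg} holds and $\|g-1\|_{C^{q+1}}\le\ep^{\gamma/2}$. It has probability $1-O(\ep^\infty)$, by Proposition \ref{prop:signature} and Lemmas \ref{lem:shift} and \ref{lem:extension}. By the Cauchy--Schwarz inequality, its complement contributes $O(\ep^\infty)$ to \eqref{eq:step2}. From now on we fix $\omega\in\Omega_2$ with $Z=1$. Then $P(\cdot)$ and $F$ are bounded in $C^{q+1}$ by a deterministic constant.

\smallskip\noindent
\textit{Step 3: Lower bound on the gradient of the phase.}
Define a linear form $\Theta$ on $\mathbb T$ by $\Theta(e_w)=\theta\cdot V_w\id(y_s)$. Then $F(x)=\Theta(g(x))$, and
\[
\partial_aF(x)=\lambda_x(Y_a(x)),\qquad\text{where }\lambda_x(U):=\Theta(g(x)U),\quad U\in\fn .
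\]
If $U$ is one of the elements in \eqref{eq:hormander}, then $\Theta(U)=\theta\cdot V_U(y_s)$ and $|\lambda_x(U)-\Theta(U)|\le c\,\ep^{\gamma/2}$. These elements are homogeneous of weight at most $\ell$. Hence \eqref{eq:hormander} gives $|\lambda_x\circ\Delta_\ep|\ge c\,\ep^\ell$ for all $x$, when $\ep$ is small. Setting $\vartheta=\ep^{\ell+2}$, we deduce from \eqref{eq:nondeg} that, for small $\ep$,
\begin{equation}\label{eq:gradient}
\Leb\{x;\ |\nabla F(x)|\le2\vartheta\}\le\ep^q .
\end{equation}

\smallskip\noindent
\textit{Step 4: Integration by parts.}
Let $\chi$ be a smooth function on $\R^{\ca_n}$, equal to $0$ on the unit ball and to $1$ outside the ball of radius $2$. Split the inner integral in \eqref{eq:step2} using $\chi(\nabla F/\vartheta)$ and $1-\chi(\nabla F/\vartheta)$. By \eqref{eq:gradient}, the second part is at most $c\|W\|_\infty\ep^q$.

In the first part, integrate by parts $q$ times along the vector field $\nabla F/|\nabla F|^2$. On $\{|\nabla F|\ge\vartheta\}$, the derivatives of order $j\le q$ of this field are $O(\vartheta^{-1-j})$, and those of $\chi(\nabla F/\vartheta)$ are $O(\vartheta^{-j})$. The first part is therefore bounded by
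\[
c\,\|W\|_{C^q}\,(|\xi|\vartheta^2)^{-q}=c\,\|W\|_{C^q}\,\ep^q .
\]
Taking expectations and using \eqref{eq:step1}, we obtain \eqref{eq:fourier}.

\smallskip\noindent
\textit{Step 5: Conclusion.}
We have shown that $|\Phi(\xi)|\le c_q|\xi|^{-q/\kappa}$ for every $q$, as soon as $|\xi|\ge\max(t^{-\kappa},c_q)$. Also $|\Phi|\le\|\phi\|_\infty$. Hence
\[
\int_{\R^m}|\xi|^{|\alpha|}|\Phi(\xi)|\,d\xi\le c_\alpha\,t^{-\kappa(m+|\alpha|)}
\]
for all $\alpha$. By Fourier inversion, the measure $\phi(z)\,\bp(t<\zeta,\,y_t\in dz)$ has a smooth density whose derivatives obey the same bounds. Taking $\phi=1$ near a given compact subset of $\co$ proves the theorem. \qed

\begin{proof}[Proof of Corollary \ref{cor:global}]
Only $\zeta=\infty$ has to be checked, and for $C_b^\infty$ vector fields it was recalled in Section \ref{sec:prelim}. In the nilpotent case, take $N$ larger than the step of nilpotency and than $1/H$. Then $e_i\mapsto V_i$ extends to a Lie algebra homomorphism on $\fg$. By Palais' theorem \cite[Chapter IV]{Pa}, a finite dimensional Lie algebra generated by complete vector fields consists of complete vector fields and integrates to a global action. Thus the simply connected group $G$ acts smoothly on $\R^m$ from the right, with $e_i$ generating the flow of $V_i$. The path $t\mapsto\bx_{0t}$ solves the rough equation along the left invariant fields $e_i$ on $G$. By the chain rule, $y_t=y_0\cdot\bx_{0t}$ solves \eqref{eq:sde} on all of $[0,T]$.
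\end{proof}

\subsection{Examples}\label{sec:examples}
We take $T=1$. For $1/3<H<1/2$ and $d\ge2$, let $\bb$ be the canonical lift and $\mathbb A=\frac12(\bb^{12}-\bb^{21})$. Let $f$ be a real process with $f_0=0$ which is $2\gamma$-H\"older for all $\gamma<H$. Adding $f_t-f_s$ to $\bb^{12}_{st}$ and subtracting it from $\bb^{21}_{st}$ gives another lift, which we call $\bb(f)$. Using $\bb(f)$ instead of $\bb$ amounts to adding the term $[V_1,V_2](y_t)\,df_t$ to \eqref{eq:sde}.

\begin{example}[Both parts of Hypothesis \ref{hyp:lift} are needed]
Let $1/3<H<1/2$, $d=2$, $m=3$, $y_0=0$ and
\[
V_0=0,\qquad V_1=\partial_1-\tfrac12z_2\,\partial_3,\qquad V_2=\partial_2+\tfrac12z_1\,\partial_3 .
\]
These fields satisfy all the assumptions of \cite{HT}. The solution driven by $\bb(f)$ is $y_t=(B_t,\mathbb A_{0t}+f_t)$.

\smallskip\noindent
(a) For $f_t=-t\,\mathbb A_{01}$, the lift satisfies Hypothesis \ref{hyp:lift}(b) but is not adapted, and $y^3_1=0$.

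\smallskip\noindent
(b) We now construct an adapted lift which satisfies Hypothesis \ref{hyp:lift}(b) for $k=0$, and for which $y_1$ has a singular law. Write $u\wedge v=\frac12(u_1v_2-u_2v_1)$. Let $\ep_n=2^{-n^2}$, $s_n=1-\ep_n$ and $\ell_n=n\ep_n^{2H}$, and let $b_n$ be a point of $\ep_n^H\Z^2$ closest to $B_{s_n}$. Take $f=0$ on $[0,s_1]$. On $[s_n,s_{n+1}]$ let $f$ be affine, with increment in $[0,\ell_n)$ chosen so that
\[
\mathbb A_{0s_n}+f_{s_{n+1}}-b_n\wedge B_{s_n}\in\ell_n\Z .
\]
Then $f$ is adapted, and its $2\gamma$-H\"older norm is at most $c\sum_nn\ep_n^{2H-2\gamma}<\infty$. By Chen's relation, modulo $\ell_n\Z$,
\[
y_1^3-b_n\wedge B_1\equiv\mathbb A_{s_n1}+(B_{s_n}-b_n)\wedge(B_1-B_{s_n})+f_1-f_{s_{n+1}} .
\]
The right side is $O(\ep_n^{2H})$ in $L^1$, and $B_1-b_n$ is $O(\ep_n^H)$ in $L^1$. So with probability tending to one, $y_1$ belongs to the set $S_n$ of those $(u,z)\in\R^2\times\R$ for which some $b\in\ep_n^H\Z^2$ satisfies
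\[
|u-b|\le n^{1/4}\ep_n^H,\qquad\operatorname{dist}(z-b\wedge u,\ell_n\Z)\le n^{1/4}\ep_n^{2H}.
\]
For each $u$ there are $O(n^{1/2})$ possible points $b$, and each allows a proportion $O(n^{-3/4})$ of the values of $z$. The measure of $S_n$ in any fixed ball thus tends to zero, and the law of $y_1$ is singular.
\end{example}

\begin{example}[The bracket condition at $y_0$ is not enough]
Let $m=2$, $y_0=0$ and $V_1=\partial_1$. Let $\chi$ be smooth and supported in $[-1,1]$, with $\chi'(0)\ne0$. In both cases below $[V_1,V_0](0)=\chi'(0)\partial_2$, so that $y_0\in\co$. We use the standard consequence of \eqref{eq:cm} that $B$ stays within distance $1$ of $h\in\ch$ on $[0,1]$ with probability at least $c\,e^{-\|h\|^2_\ch/2}$.

\smallskip\noindent
(a) Let $H\in(0,1)$, $d=1$ and $V_0=(\chi(z_1)-z_1^4z_2)\partial_2$. The lift is unique, $y^1=B$, and
\[
y^2_1=\int_0^1\chi(B_u)\exp\Big(-\int_u^1B_v^4\,dv\Big)du .
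\]
For large $L$, with probability at least $e^{-cL^2}$ we have $B\ge2$ on $[\frac13,1]$, $B\ge L$ on $[\frac13,\frac23]$ and $B_1\le4$. On this event $y_1^1\in[2,4]$ and $|y^2_1|\le c\,e^{-L^4/3}$. Hence $y_1$ has no locally bounded density.

\smallskip\noindent
(b) Let $1/3<H<1/2$ and $d=3$, and take the $C_b^\infty$ vector fields
\[
V_0=\chi(z_1)\partial_2,\qquad V_2=-\sin z_1\tanh z_2\,\partial_2,\qquad V_3=0 .
\]
The lift $\bb(f)$ with $f_t=\int_0^t(B^3_u)^4du$ is admissible. Fix an event of positive probability, depending only on $(B^1,B^2)$, on which the canonical lift of $(B^1,B^2)$ has bounded norm and $|B^1-2\pi|\le1$ on $[\frac12,1]$. Intersect it with the independent event that $|B^3|\le1$ on $[0,\frac12]$ and $B^3\ge L$ on $[\frac34,1]$. The intersection has probability at least $e^{-cL^2}$ for large $L$. On it, $y_{1/2}$ is bounded uniformly in $L$, and
\[
\sinh y^2_1=\sinh y^2_{1/2}\,\exp\Big(-\int_{1/2}^1\sin B^1_u\,dB^2_u-\int_{1/2}^1\cos B^1_u\,df_u\Big).
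\]
The first integral is bounded and the second is at least $L^4/8$. Thus $|y^1_1-2\pi|\le1$ and $|y_1^2|\le c\,e^{-L^4/8}$, and again $y_1$ has no locally bounded density.
\end{example}

\end{document}
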